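\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{question}[subsection]{Question}

\newcommand{\Int}{\mathbb{Z}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
\newcommand{\Derived}{\mathsf{D}}
\newcommand{\Tri}{\mathsf{T}}
\newcommand{\Sri}{\mathsf{S}}
\newcommand{\compact}{\mathsf{c}}
\newcommand{\loc}{\mathrm{Loc}}
\newcommand{\thick}{\mathrm{Thick}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
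\newcommand{\ext}{\mathrm{Ext}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\fib}{fib}
\newcommand{\vv}{\mathcal{V}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title{Thick subcategories in the string topology of compact Lie groups over the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the thick subcategories of compact parametrized spectra over a connected compact Lie group $G$, that is, of compact $\sphere[\Omega G]$-modules. They correspond to the unions of closed sets defined by finitely generated invariant ideals of $\MU_*(\Omega G)$. For the trivial group this is the theorem of Hopkins and Smith. The classification extends to other coefficients and to many homogeneous spaces, and it decides when one object of the string topology category builds another. It is deduced from a thick subcategory theorem for $\EE_2$-rings whose complex bordism is an even complete intersection. We also prove a periodicity theorem for the connective rings in this class.
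\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold and let $k$ be a commutative ring spectrum. A closed submanifold $N\subset M$ gives a compact module $X_N=k[F_N]$ over the group ring $k[\Omega M]$, where $F_N$ is the homotopy fibre of the inclusion. Such modules are the objects of the \emph{string topology category} of Blumberg, Cohen and Teleman~\cite{BCT}. Shamir~\cite{Shamir} showed that basic questions about this category come down to deciding when one compact module is finitely built from another. This leads to the following question.

\begin{question}
\label{que: main}
What are the thick subcategories of compact $k[\Omega M]$-modules?
\end{question}

Shamir gave an answer when $k$ is an ordinary regular ring and $H_*(\Omega M;k)$ is an even polynomial ring which lifts to Hochschild cohomology. His examples are the simply connected compact Lie groups over $\mathbb{Q}$ and the groups $SU(n)$ over $\Int$. Both~\cite{BCT} and~\cite{Shamir} also consider ring spectra as coefficients, and the universal case is the sphere spectrum $\sphere$. Here the question is of a different kind. Already when $M$ is a point, its answer is the thick subcategory theorem of Hopkins and Smith~\cite{HS}.

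We answer Question~\ref{que: main} over $\sphere$ for all connected compact Lie groups. The answer is given in terms of complex bordism.

\begin{definition}
\label{def: main}
An $\EE_2$-ring $R$ is \emph{$\MU$-even} if $\MU_*R$ is concentrated in even degrees. We then write $\Lambda_R$ for the commutative ring $\MU_*R$ with its grading forgotten. We call $R$ \emph{$\MU$-regular} if, moreover, $\Lambda_R$ is a polynomial ring on at most countably many variables over a regular Noetherian ring.

The \emph{support} $\supp X\subset\spec\Lambda_R$ of a compact $R$-module $X$ is the support of the $\Lambda_R$-module $\MU_*X$. The support of a subcategory is the union of the supports of its objects. An ideal of $\Lambda_R$ is \emph{invariant} if it is homogeneous and an $\MU_*\MU$-subcomodule. A subset of $\spec\Lambda_R$ is \emph{admissible} if it is a union of closed sets $\vv(I)$, with $I$ invariant and finitely generated.
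\end{definition}

The rings $\sphere$, $\MU$, $\mathrm{ku}$, $\mathrm{KU}$, $\mathrm{tmf}$ and all ordinary regular Noetherian rings are $\MU$-regular. If $G$ is a connected compact Lie group and $k$ is $\MU$-regular, then $k[\Omega G]$ is an $\MU$-even $\EE_2$-ring. For a closed subgroup $H\subset G$ we define the support of a compact $k[\Omega(G/H)]$-module by restricting it to $k[\Omega G]$.

\begin{theorem}
\label{thm: Lie}
Let $k$ be an $\MU$-regular commutative ring spectrum, for instance $k=\sphere$, and let $G$ be a connected compact Lie group. Then support gives an inclusion preserving bijection
\[
\left\{\begin{array}{c}\text{Thick subcategories of}\\ \text{compact $k[\Omega G]$-modules}\end{array}\right\}
\longrightarrow
\left\{\begin{array}{c}\text{Admissible subsets of}\\ \spec \MU_*(k[\Omega G])\end{array}\right\}.
\]
More generally, let $M=G/H$, where $H$ is a closed subgroup isomorphic to a product of groups $U(n)$, $SU(n)$ and $Sp(n)$. Then the thick subcategories of compact $k[\Omega M]$-modules correspond to the admissible subsets of $\supp k[\Omega M]$.
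\end{theorem}

The second part covers all flag manifolds $G/T$ and the complex and quaternionic Grassmannians and Stiefel manifolds. Some condition on $H$ is necessary (Example~\ref{ex: Wu}). The classification is finer than ordinary support and chromatic type taken together, even for $G=SU(2)$ (Example~\ref{ex: SU2}).

Blumberg, Cohen and Teleman asked when the endomorphism ring of $X_N$ has the same Hochschild cohomology as $k[\Omega M]$. A comparison map $\varphi_N$ between the two is defined in~\cite[Section 4]{Shamir}. Theorem~\ref{thm: Lie} gives spectral versions of the two geometric theorems of that paper.

\begin{corollary}
\label{cor: string}
Let $M=G/H$ be as in Theorem~\ref{thm: Lie}, and let $N,N'\subset M$ be nonempty closed submanifolds.
\begin{enumerate}
\item If $k$ is $\MU$-regular, the evaluation map $\Hom(X_N,X_{N'})\otimes_{\End(X_N)}X_N\to X_{N'}$ is an equivalence if and only if $\supp X_{N'}\subset\supp X_N$.
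\item If $M$ is simply connected and $k$ is any connective commutative ring spectrum, then $\varphi_N:HH^*(k[\Omega M]\,|\,k)\to HH^*(\End(X_N)\,|\,k)$ is an isomorphism.
\end{enumerate}
\end{corollary}

These results come from a theorem about ring spectra in general. The existing classifications, due to Shamir~\cite{Shamir}, Dell'Ambrogio and Stanley~\cite{DS} and Mathew~\cite{MathewThick,MathewRational}, ask for regular homotopy groups, for an even periodic derived stack which is regular, or for rational coefficients. None of them applies to $\sphere[\Omega G]$. We put the hypothesis on $\MU_*R$ instead of $\pi_*R$, and we allow singularities, which do occur in the loop homology of Lie groups with torsion.

\begin{theorem}
\label{thm: general}
Let $R$ be an $\MU$-even $\EE_2$-ring which satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] $R$ is $\MU$-regular.
\item[(b)] $R$ is an $\EE_2$-algebra over an $\MU$-regular commutative ring spectrum $k$, and $\Lambda_R\cong\Lambda_k[x_1,\dots,x_m]/J$ as a $\Lambda_k$-algebra. Here $J$ is finitely generated and, at each prime containing it, is generated by a regular sequence.
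\end{enumerate}
Then support is a bijection from the thick subcategories of compact $R$-modules to the admissible subsets of $\spec\Lambda_R$. Its inverse sends $\mathcal U$ to $\{X\mid\supp X\subset\mathcal U\}$.
\end{theorem}

For example, this classifies the thick subcategories of compact modules over Ravenel's spectra $X(n)$ and over connective $\mathrm{tmf}$. As for the sphere, the classification comes with periodic self-maps.

\begin{theorem}
\label{thm: periodicity}
Let $R$ be a connective ring as in Theorem~\ref{thm: general}, for instance $\sphere[\Omega G]$. Let $I$ be a finitely generated invariant ideal containing a prime number $p$. Let $\theta\in\MU_{2d}R$, with $d>0$, be primitive in the comodule $\MU_*R/I$. Then every compact module $X$ with $\supp X\subset\vv(I)$ has a self-map $f:\Sigma^{2dN}X\to X$, for some $N>0$, such that $\MU\otimes f$ is multiplication by $\theta^N$.
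\end{theorem}

The proof of Theorem~\ref{thm: general} has two halves. The first shows that supports determine thick subcategories. The nilpotence theorem~\cite{DHS} reduces this to a statement about $\MU\otimes R$. At a regular point we then use a residue field. At a singular point we show that the diagonal bimodule finitely builds a free one. This is a form of the complete intersection condition studied by Benson, Greenlees and Shamir~\cite{BGS}.

The second half constructs a compact module with support $\vv(I)$. For $R=\sphere$ this is Mitchell's theorem~\cite{Mitchell} on the existence of complexes of type $n$. We find a module $C$ whose rank jumps exactly along $\vv(I)$, and we cut out the jump locus with a Young symmetrizer. The symmetrizers are those of J.~Smith~\cite[Appendix C]{Ravenel}, which Kuhn and Lloyd~\cite{KL} also use to detect ranks. The difficulty is that modules over an $\EE_2$-ring have no braiding, so that neither symmetric groups nor braid groups act on tensor powers. We show that a single homotopy class obstructs interchanging the factors of $C\otimes_RC$, and that $C$ can be chosen so that this class vanishes.

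Applied to $R[t]$, the same construction produces the self-maps of Theorem~\ref{thm: periodicity}, with no use of vanishing lines in an Adams spectral sequence. The passage from one self-map to all of them is that of~\cite{HS}. For a recent extension of the periodicity theorem in another direction, to equivariant spectra, see Burklund, Hausmann, Levy and Meier~\cite{BHLM}. Our results concern compact objects only, and we make no claim about localizing subcategories.

\subsection*{Organization of this paper}
Section~\ref{sec: supports} sets up supports and verifies that $k[\Omega G]$ satisfies condition (b). Section~\ref{sec: local} treats the local problem at one prime ideal. Section~\ref{sec: realizing} constructs modules with prescribed support. The main results are proved in Section~\ref{sec: proofs}, which ends with examples.

\subsection*{Notation and terminology}
We use the $\infty$-categories of~\cite{HA}. Commutative means $\EE_\infty$, the symbol $\otimes$ is the smash product, and $k[Y]=k\otimes\Sigma^\infty_+Y$. We write $\Derived(R)$ for the category of left $R$-modules and $\Derived(R)^\compact$ for its compact objects. The thick and localizing subcategories generated by $X$ are $\thick(X)$ and $\loc(X)$. A ring spectrum is \emph{even} if its odd homotopy groups vanish, and \emph{even periodic} if it also has a unit in degree $2$. Periodic complex bordism is the commutative ring spectrum $\MUP\simeq\bigoplus_{i\in\Int}\Sigma^{2i}\MU$.

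We use two facts from~\cite[Section 2]{Neeman}. If $\Tri\subset\Derived(R)^\compact$ is thick, then $\loc(\Tri)\cap\Derived(R)^\compact=\Tri$. Also, every map from a compact object to an object of $\loc(\Tri)$ factors through an object of $\Tri$.

\section{Supports in complex bordism}
\label{sec: supports}

\subsection*{Modules over an $\EE_2$-ring}
Let $B$ be an $\EE_2$-ring. The category $\Derived(B)$ is monoidal with unit $B$, compact objects have left and right duals, and base change along a map of $\EE_2$-rings is monoidal~\cite[Section 7.1]{HA}. There is no braiding in general. However, spectra act centrally: there are equivalences
\begin{equation}
\label{eq: central}
(F\otimes B)\otimes_BX\simeq F\otimes X\simeq X\otimes_B(F\otimes B),
\end{equation}
natural in the spectrum $F$ and the module $X$.

Since $B$ generates $\Derived(B)$, the module $X\otimes_BY$ lies in both $\loc(X)$ and $\loc(Y)$. It lies in $\thick(X)$ if $Y$ is compact, and in $\thick(Y)$ if $X$ is compact. An element $a\in\pi_*B$ acts naturally on every module $X$ by $a\otimes_BX$.

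Localization at a prime $\pp\subset\pi_0B$ kills a two-sided ideal of $\Derived(B)$, so it is monoidal. Hence $B_\pp$ is an $\EE_2$-ring with the usual universal property, and it is an $\EE_2$-algebra over $k$ if $B$ is.

\subsection*{Koszul objects}
For $a\in\pi_0B$ let $B/a$ be the cofibre of $a$. For a finite sequence $x=(x_1,\dots,x_n)$ in $\pi_0B$ put
\[B/x=B/x_1\otimes_B\cdots\otimes_BB/x_n,\qquad W/x=B/x\otimes_BW.\]
The next lemma is standard; compare~\cite[Section 2]{BIK}.

\begin{lemma}
\label{lem: Koszul}
\begin{enumerate}
\item If $(x)\subset\sqrt{(y)}$, then $W/y\in\thick(W/x)$.
\item $W/(ab,x)\in\thick(W/(a,x)\oplus W/(b,x))$.
\item Suppose $B$ is even periodic and $\pi_0B$ is coherent. If $W$ and $W'$ are compact, then each $\pi_i\Hom_B(W,W')$ is a finitely presented $\pi_0B$-module. If moreover $\pi_0B$ is local, $W\neq0$ and $x$ lies in the maximal ideal, then $W/x\neq0$.
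\end{enumerate}
\end{lemma}
\begin{proof}
The modules on which $a$ acts nilpotently form a thick subcategory, which contains every module $U/a$. If $U$ belongs to this subcategory, then $U\in\thick(U/a)$. Thus each $y_j$, and hence each $x_i$, acts nilpotently on $B/y$. So $B/y\in\thick(B/x\otimes_BB/y)\subset\thick(B/x)$, and we tensor with $W$ to get (1). Part (2) is the octahedral axiom. Part (3) follows from induction over cells and Nakayama's lemma.
\end{proof}

\subsection*{Supports and invariant ideals}
For an $\MU$-even $\EE_2$-ring $R$ we write
\[B=\MUP\otimes R,\qquad \Lambda=\Lambda_R=\pi_0B,\qquad \Gamma=\pi_0(\MUP\otimes\MUP\otimes R).\]
The ring $B$ is even periodic, and $\pp\in\supp X$ if and only if $B_\pp\otimes_RX\neq0$.

There are two ring maps $\eta_L,\eta_R:\Lambda\to\Gamma$, which use the first and the second copy of $\MUP$ respectively. The ring $\Gamma$ is free over $\Lambda$ through either map, and $\MUP\otimes\MUP\otimes R$ is even. An ideal $I$ is invariant exactly when $\eta_L(I)\Gamma=\eta_R(I)\Gamma$; the periodicity of $\MUP$ accounts for the homogeneity in Definition~\ref{def: main}.

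Polynomial rings over Noetherian rings are coherent, and so are their quotients by finitely generated ideals. Hence $\Lambda$ is coherent in both cases of Theorem~\ref{thm: general}.

\begin{lemma}
\label{lem: support is admissible}
Suppose $\Lambda$ is coherent and $X$ is compact. Let $I_X$ be the kernel of the map $\Lambda\to\pi_0(\MUP\otimes\End_R(X))$. Then $I_X$ is finitely generated and invariant, and $\supp X=\vv(I_X)$.
\end{lemma}
\begin{proof}
By compactness, $\MUP\otimes\End_R(X)=\End_B(\MUP\otimes X)$. So $I_X$ is the annihilator of the identity of $\MUP\otimes X$, which gives $\supp X=\vv(I_X)$. It is finitely generated by Lemma~\ref{lem: Koszul}(3). By flatness, both $\eta_L(I_X)\Gamma$ and $\eta_R(I_X)\Gamma$ equal the kernel of $\Gamma\to\pi_0(\MUP\otimes\MUP\otimes\End_R(X))$.
\end{proof}

\subsection*{Nilpotence}
The nilpotence theorem~\cite[Theorem 1]{DHS} says that, for any ring spectrum $A$, the kernel of $\pi_*A\to\MU_*A$ consists of nilpotent elements. In particular $A=0$ if $\MUP\otimes A=0$.

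\begin{lemma}
\label{lem: nilpotence}
Let $R$ be an $\EE_1$-ring, let $\Tri\subset\Derived(R)^\compact$ be thick and let $X$ be compact. If $\MUP\otimes X$ lies in the thick subcategory of $\Derived(\MUP\otimes R)$ generated by $\MUP\otimes\Tri$, then $X\in\Tri$.
\end{lemma}
\begin{proof}
Let $L$ be the localization with kernel $\loc(\Tri)$. For compact $Y$ we have
\[\Hom_{\MUP\otimes R}(\MUP\otimes Y,\MUP\otimes LX)\simeq\MUP\otimes\Hom_R(Y,LX).\]
This vanishes for $Y\in\Tri$, so by hypothesis it vanishes for $Y=X$. But $\Hom_R(X,LX)\simeq\End_R(LX)$ is a ring spectrum. Hence $LX=0$, and $X\in\Tri$.
\end{proof}

\subsection*{Within the main example}
Let $G$ be a connected compact Lie group. Since $\Omega G\simeq\Omega^2BG$, the ring $k[\Omega G]$ is an $\EE_2$-algebra over $k$. Its modules are the local systems of $k$-modules on $G$, and their tensor product is convolution.

\begin{lemma}
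\label{lem: loop group is ci}
If $k$ is $\MU$-regular, then $k[\Omega G]$ is $\MU$-even and satisfies condition \textup{(b)} of Theorem~\ref{thm: general}.
\end{lemma}
\begin{proof}
Let $\Omega_0G$ be the component of the constant loop. By Bott~\cite{Bott}, $H_*(\Omega_0G;\Int)$ is torsion free, concentrated in even degrees and finitely generated as a ring. So $\MU_*(\Omega_0G)$ is even and free over $\MU_*$, and its base change to $\Int$ is $H_*(\Omega_0G;\Int)$.

Lift homogeneous ring generators to get a surjection $\MU_*[x_1,\dots,x_m]\to\MU_*(\Omega_0G)$. By freeness, the base change to $\Int$ of its kernel is the kernel of $\Int[x_1,\dots,x_m]\to H_*(\Omega_0G;\Int)$. That ideal is finitely generated, so the first kernel is too, by the graded Nakayama lemma.

It follows that $\MU_*(\Omega G)=\MU_*(\Omega_0G)\otimes\Int[\pi_1G]$ is a free, finitely presented, commutative Hopf algebra over $\MU_*$. The same then holds for $\Lambda_{k[\Omega G]}=\Lambda_k\otimes_{\MU_*}\MU_*(\Omega G)$ over $\Lambda_k$. Group schemes of finite type over a field are local complete intersections~\cite[VII$_{\mathrm B}$, 5.5.1]{SGA3}. Finally, if a flat algebra of finite presentation has local complete intersection fibres, then the kernel of any presentation by finitely many variables is finitely generated and locally generated by a regular sequence~\cite[19.3.7]{EGA}.
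\end{proof}

\section{Quotients and complete intersections}
\label{sec: local}

In this section we show that, after localizing at a prime, every nonzero compact module finitely builds a Koszul object.

\subsection*{Ring objects}
The second part of the next lemma is a case of a theorem of Hahn and Wilson~\cite{HW}.

\begin{lemma}
\label{lem: quotients}
Let $B$ be an even $\EE_2$-ring.
\begin{enumerate}
\item Let $A$ be a countable free abelian group. Every homomorphism $A\to(\pi_0B)^\times$ is induced by a map of $\EE_2$-rings $\sphere[A]\to B$.
\item Suppose $\pi_0B$ is local and $x_1,x_2,\dots$ lie in its maximal ideal. Then each $B/(x_1,\dots,x_n)$ is an algebra in $\Derived(B)$, and so is the colimit of these modules. In each case the unit is the canonical map from $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\GL_1B\simeq\Omega^2Z$ with $Z$ simply connected. The odd homotopy groups of $Z$ vanish, and $K(A,2)$ has a cell structure with only even cells. Hence the given homomorphism $A\to\pi_2Z$ is induced by a map $K(A,2)\to Z$. Looping twice and passing to group rings gives (1).

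For (2), apply (1) to the units $1+x_i$. The modules in question are the base changes of the algebra $\sphere$ along $\sphere[\Int^n]\to B$ and $\sphere[A]\to B$.
\end{proof}

\subsection*{Regular local rings}
Let $Q$ be a polynomial ring on variables $y_1,y_2,\dots$ over a regular Noetherian ring $Q_0$, and let $\qq\subset Q$ be a prime. The ring $Q_\qq$ is the union of the regular local rings obtained by localizing $Q_0[y_1,\dots,y_n]$. Each of these is flat over the previous one, and the closed fibre is a field or a discrete valuation ring. So a regular system of parameters at one stage extends to the next. Thus the maximal ideal of $Q_\qq$ is generated by a finite or countable regular sequence.

\begin{lemma}
\label{lem: regular}
Let $P$ be an even periodic $\EE_2$-ring with $\pi_0P\cong Q_\qq$, and let $Y$ be a nonzero compact $P$-module. Then $P/x\in\thick(Y)$ for some finite sequence $x$ in the maximal ideal.
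\end{lemma}
\begin{proof}
Take a regular sequence $x_1,x_2,\dots$ generating the maximal ideal. Put $K_n=P/(x_1,\dots,x_n)$ and let $K$ be the colimit of the $K_n$. These are algebras by Lemma~\ref{lem: quotients}, and $\pi_*K$ is a graded field.

Suppose $K\otimes_PY=0$. As $Y$ is compact, the unit map $Y\to K_n\otimes_PY$ is null for some $n$. Since $K_n$ is an algebra, this forces $K_n\otimes_PY=0$, contrary to Lemma~\ref{lem: Koszul}(3). So $K\otimes_PY$ is a nonzero $K$-module, and therefore a sum of suspensions of $K$. Hence $K\in\loc(Y)$.

The unit $P\to K$ then factors through some $Y'\in\thick(Y)$. By compactness of $Y'$ and $P$, so does the unit $P\to K_n$ for large $n$. The composite
\[K_n\to K_n\otimes_PY'\to K_n\otimes_PK_n\to K_n\]
is the identity, so $K_n\in\thick(Y')\subset\thick(Y)$.
\end{proof}

\subsection*{Complete intersections}

\begin{proposition}
\label{pro: ci}
Let $P$ be an even commutative ring spectrum. Let $B$ be an $\EE_1$-algebra over $P$ such that $\pi_*B=\pi_*P/(f_1,\dots,f_c)$, where $f_1,\dots,f_c$ is a regular sequence in $\pi_0P$. Then $B\otimes_PY\in\thick_{\Derived(B)}(Y)$ for every $B$-module $Y$.
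\end{proposition}
\begin{proof}
Let $E=B\otimes_PB^\op$. The exact functor $-\otimes_BY:\Derived(E)\to\Derived(B)$ sends $B$ to $Y$ and $E$ to $B\otimes_PY$. So it suffices to prove that $E\in\thick_{\Derived(E)}(B)$.

By~\cite[Proposition 3.6]{Angeltveit}, the ring $A=\pi_*E$ is the exterior algebra over $A_0=\pi_*B$ on $c$ classes of degree one. Let $\mm$ be the ideal they generate. It acts trivially on $\pi_*B$, for parity reasons. Give $A$ a second grading by word length, which we call weight.

We claim that $\ext^s_A(\mm^j,A_0)$ is concentrated in weight $j+s$. For $j=0$ this is clear. The exact sequence
\[\ext^s_A(\mm^j,A_0)\to\ext^s_A(\mm^{j+1},A_0)\to\ext^{s+1}_A(\mm^j/\mm^{j+1},A_0)\]
has its first term in weight $j+s$, by induction. Its last term lies in weight $j+s+1$, because $\ext_A(A_0,A_0)$ is polynomial on classes of weight one in $\ext^1$. The bar resolution shows that the middle term lies in weights at least $j+s+1$. This proves the claim.

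Now suppose $E_j$ is an $E$-module with $\pi_*E_j\cong\mm^j$. Consider the spectral sequence $\ext_A(\mm^j,A_0)\Rightarrow\pi_*\Hom_E(E_j,B)$ of~\cite[IV.4.1]{EKMM}. By the claim, it is concentrated in total degrees congruent to $j$ modulo $2$. So it collapses, and every homomorphism $\mm^j\to A_0$ is realized. In particular, the projection $\mm^j\to\mm^j/\mm^{j+1}$ is realized by a map from $E_j$ to a finite sum of copies of $\Sigma^jB$. Its fibre $E_{j+1}$ has homotopy $\mm^{j+1}$. Starting from $E_0=E$ we reach $E_{c+1}=0$, so $E\in\thick(B)$.
\end{proof}

\begin{proposition}
\label{pro: local}
Let $R$ be as in Theorem~\ref{thm: general}, let $B=\MUP\otimes R$ and let $\pp\in\spec\Lambda$. If $Y$ is a nonzero compact $B_\pp$-module, then $B_\pp/x\in\thick(Y)$ for some finite sequence $x$ in $\pp$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem: Koszul}(1) we can clear denominators, so it is enough to find $x$ in $\pp\Lambda_\pp$. Case (a) is then Lemma~\ref{lem: regular}.

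In case (b), let $\qq\subset\Lambda_k[x_1,\dots,x_m]$ be the preimage of $\pp$. Put $u_i=x_i$ if $x_i\notin\qq$, and $u_i=1+x_i$ otherwise. These elements become units in $\Lambda_\pp$. Lemma~\ref{lem: quotients}(1) gives an $\EE_2$-map $\sphere[\Int^m]\to B_\pp$ which sends the generators to them. It extends to an $\EE_2$-map
\[P=\big((\MUP\otimes k)[\Int^m]\big)_\qq\longrightarrow B_\pp.\]
The ring $P$ is commutative and even periodic, and $\pi_0P=\Lambda_k[x_1,\dots,x_m]_\qq$. The map makes $B_\pp$ an $\EE_1$-algebra over $P$, whose homotopy is the quotient of $\pi_*P$ by a finite regular sequence. In particular $B_\pp$, and hence $Y$, is a compact $P$-module.

Lemma~\ref{lem: regular} gives $P/x\in\thick_{\Derived(P)}(Y)$. Extending scalars and using Proposition~\ref{pro: ci}, we get $B_\pp/x\in\thick(B_\pp\otimes_PY)\subset\thick(Y)$.
\end{proof}

\begin{corollary}
\label{cor: tensor}
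For $R$ as in Theorem~\ref{thm: general} and compact modules $X$ and $Y$,
\[\supp(X\otimes_RY)=\supp X\cap\supp Y.\]
\end{corollary}
\begin{proof}
The left side is clearly contained in the right. Let $\pp$ lie in both supports, and let $X'$ and $Y'$ be the base changes to $B_\pp$. By Proposition~\ref{pro: local}, $\thick(X'\otimes_{B_\pp}Y')$ contains $Y'/x$ for some $x$ in $\pp$. This module is nonzero by Lemma~\ref{lem: Koszul}(3).
\end{proof}

\section{Realizing invariant ideals}
\label{sec: realizing}

The result of this section needs no regularity and does not use the nilpotence theorem.

\begin{theorem}
\label{thm: realization}
Let $R$ be an $\MU$-even $\EE_2$-ring such that $\Lambda_R$ is coherent. For every finitely generated invariant ideal $I$ there is a compact $R$-module with support $\vv(I)$.
\end{theorem}

\subsection*{A section which vanishes along $\vv(I)$}
Choose generators $\theta_1,\dots,\theta_m$ of $I$, with $m\geq1$. Together they form an element of $\pi_0(F_\infty\otimes R)$, where $F_\infty=\MUP^{\oplus m}$. The spectrum $F_\infty$ has a cell structure with only even cells, and it is the filtered colimit of its finite subcomplexes. So the element lifts to $s\in\pi_0(F\otimes R)$ for some finite subcomplex $F\neq0$. We are free to enlarge $F$, replacing $s$ by its image.

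Let $r$ be the number of cells of $F$. Put $V=F\otimes R$ and define $C$ by the cofibre sequence of $R$-modules
\[R\xrightarrow{\ s\ }V\xrightarrow{\ q\ }C.\]
The $B$-module $B\otimes_RV$ is free on $r$ generators of degree zero. So $s$ determines a vector $(s_1,\dots,s_r)\in\Lambda^r$.

\begin{lemma}
\label{lem: coordinates}
The elements $s_1,\dots,s_r$ generate $I$.
\end{lemma}
\begin{proof}
Regard $\Gamma$ as a free $\Lambda$-module through $\eta_L$. The inclusion $F\subset F_\infty$ induces a split injection $\Lambda^r\to\Gamma^m$, which sends our vector to $(\eta_R\theta_1,\dots,\eta_R\theta_m)$. So $(s_1,\dots,s_r)$ is the ideal generated by the values of all $\Lambda$-linear maps $\Gamma\to\Lambda$ on the elements $\eta_R\theta_i$. These values lie in $I$, because $I$ is invariant. The multiplication of $\MUP$ gives such a linear map, and it sends $\eta_R\theta_i$ to $\theta_i$.
\end{proof}

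\subsection*{An interchange map}
The symmetric group $\Sigma_n$ acts on $V^{\otimes_Rn}\simeq F^{\otimes n}\otimes R$ by permuting the copies of $F$. Let $\sigma$ denote the transposition on $V\otimes_RV$.

\begin{lemma}
\label{lem: interchange}
If $F$ is large enough, then $C\otimes_RC$ has an endomorphism $\tau$ such that $\tau\circ(q\otimes q)\simeq(q\otimes q)\circ\sigma$.
\end{lemma}
\begin{proof}
The module $C\otimes_RC$ is the total cofibre of the square
\[\xymatrix{
R\ar[r]^-{s}\ar[d]_{s} & V\ar[d]^{1\otimes s}\\
V\ar[r]^-{s\otimes1} & V\otimes_RV,}\]
and $q\otimes q$ is the canonical map from the terminal vertex to the total cofibre. Let $a=F\otimes s:F\otimes R\to F\otimes F\otimes R$. The equivalences~\eqref{eq: central} identify $1\otimes s$ with $a$, and $s\otimes1$ with $\sigma a$. With these edges fixed, the square amounts to a path $\gamma$ from $as$ to $\sigma as$ in the space
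\[\mathrm{Map}_R(R,V\otimes_RV)=\Omega^\infty(F\otimes F\otimes R).\]

Now reflect the square in its diagonal, and compose the two maps into the terminal vertex with $\sigma$. The new square has the same four edges, and its path is the reverse of $\sigma\gamma$. Its total cofibre is again $C\otimes_RC$, but the canonical map from the terminal vertex is now $(q\otimes q)\circ\sigma$. The loop $\gamma$ followed by $\sigma\gamma$ defines a class
\[\beta\in\pi_1(F\otimes F\otimes R).\]
If $\beta=0$, the two squares are equivalent by the identity on each vertex. The induced map of total cofibres is then the required $\tau$.

The square and the equivalences~\eqref{eq: central} are natural in the pair $(F,s)$. So enlarging $F$ replaces $\beta$ by its image. The colimit of the groups $\pi_1(F\otimes F\otimes R)$ is $\pi_1(F_\infty\otimes F_\infty\otimes R)$, which is zero because $\MUP\otimes\MUP\otimes R$ is even. Hence $\beta$ vanishes for large $F$.
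\end{proof}

Fix such $F$ and $\tau$; the number $r$ is fixed from now on. On $C^{\otimes_Rn}$ let $\tau_i$ be $\tau$ applied to the factors $i$ and $i+1$. We do not claim that the $\tau_i$ satisfy any relations. Given $c\in\Int[\Sigma_n]$, write it as a noncommutative polynomial in the adjacent transpositions, and let $\tilde c$ be the same polynomial in the $\tau_i$. Then
\begin{equation}
\label{eq: intertwine}
\tilde c\circ q^{\otimes n}\simeq q^{\otimes n}\circ c .
\end{equation}

\subsection*{Young symmetrizers}

\begin{lemma}
\label{lem: Young}
For each prime number $p$ there are $n\geq1$, an element $c\in\Int[\Sigma_n]$ and an integer $h$ prime to $p$ with the following properties: $c^2=hc$, and $c$ acts as zero on $(\Int^{r-1})^{\otimes n}$ but not on $(\Int^r)^{\otimes n}$.
\end{lemma}
\begin{proof}
Let $c$ be the Young symmetrizer of the partition $((p-1)r,(p-1)(r-1),\dots,p-1)$, which has $r$ rows. Then $c^2=hc$, where $h$ is the product of the hook lengths. Also $c$ is nonzero on $(\mathbb Q^a)^{\otimes n}$ exactly when $a\geq r$~\cite[Lectures 4 and 6]{FH}. A box with leg length $l$ has arm length $(p-1)(l+1)-j$, for some $j$ with $1\leq j\leq p-1$. Its hook length $p(l+1)-j$ is therefore prime to $p$.
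\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: realization}]
For a prime number $p$ take $n$, $c$ and $h=h_p$ from Lemma~\ref{lem: Young}. Define the compact module
\[X_p=\fib\big(h-\tilde c:C^{\otimes_Rn}\to C^{\otimes_Rn}\big)\ \oplus\ \fib\big(h:R\to R\big).\]
Let $\pp\in\spec\Lambda$. Since $F$ has even cells, $\pi_0(B_\pp\otimes_RV^{\otimes n})=(\Lambda_\pp^r)^{\otimes n}$, and $\Sigma_n$ acts by permuting the factors.

\emph{Step 1: if $I\not\subset\pp$ and $h\notin\pp$, then $B_\pp\otimes_RX_p=0$.}
By Lemma~\ref{lem: coordinates} some $s_j$ is a unit in $\Lambda_\pp$. So $B_\pp\otimes_RC$ is free on $r-1$ generators of degree zero. On $\pi_0$, the map $q^{\otimes n}$ is the $n$th tensor power of a surjection $\Lambda_\pp^r\to\Lambda_\pp^{r-1}$. By~\eqref{eq: intertwine}, $\tilde c$ acts on the target $(\Lambda_\pp^{r-1})^{\otimes n}$ as $c$ does, that is, as zero. Thus $h-\tilde c$ and $h$ both become equivalences.

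\emph{Step 2: if $I\subset\pp$, there is a nonzero $B_\pp$-module $D$, independent of $p$, which is a retract of $D\otimes_RX_p$.}
Here $D\otimes_RX$ means $D\otimes_{B_\pp}(B_\pp\otimes_RX)$. Let $\ell$ generate $\pp\cap\Int$, and put $D=B_\pp/(s_1,\dots,s_r,\ell)$. It is nonzero by Lemma~\ref{lem: Koszul}(3). By Lemma~\ref{lem: quotients} it is an algebra, and $\ell$ and the $s_j$ vanish in $\pi_0D$. If $h\in\pp$ then $h$ is zero on $D$, and the second summand of $X_p$ proves the claim. So assume $h\notin\pp$.

The map $D\otimes_Rs:D\to D^r$ is a map of left $D$-modules with coordinates $s_j$, so it is null. Hence $D\otimes_Rq$ is a split monomorphism, and $D\otimes_RC\simeq D^r\oplus\Sigma D$. By induction, each $D\otimes_RC^{\otimes j}$ is a finite sum of suspensions of $D$. It follows that each of the maps
\[(D\otimes_RC^{\otimes j})\otimes_Rq\otimes_RV^{\otimes(n-j-1)},\qquad 0\leq j<n,\]
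is a split monomorphism. So is their composite $D\otimes_Rq^{\otimes n}$.

The idempotent $c/h$ has nonzero image in $(\Int[1/h]^r)^{\otimes n}$. A basis vector of this image gives a split monomorphism $D\to D\otimes_RV^{\otimes n}$ which is annihilated by $h-c$. Composing with $q^{\otimes n}$ and using~\eqref{eq: intertwine}, we get a split monomorphism $D\to D\otimes_RC^{\otimes n}$ which is annihilated by $h-\tilde c$. It factors through the fibre of $h-\tilde c$, so $D$ is a retract of that fibre.

\emph{Step 3.}
Since $h_p$ is prime to $p$, there are primes $p_1,\dots,p_e$ such that $h_{p_1},\dots,h_{p_e}$ generate the unit ideal of $\Int$. Put $X=X_{p_1}\otimes_R\cdots\otimes_RX_{p_e}$. If $I\not\subset\pp$, then some $h_{p_i}$ lies outside $\pp$, and $B_\pp\otimes_RX=0$ by Step 1. If $I\subset\pp$, then applying Step 2 repeatedly shows that $D$ is a retract of $D\otimes_RX$, so $B_\pp\otimes_RX\neq0$. Hence $\supp X=\vv(I)$.
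\end{proof}

\section{Proofs of the main results}
\label{sec: proofs}

\subsection*{Proof of Theorem~\ref{thm: general}}
The support of a thick subcategory is admissible by Lemma~\ref{lem: support is admissible}. If $\mathcal U$ is admissible, the compact modules supported in $\mathcal U$ form a thick subcategory, whose support is all of $\mathcal U$ by Theorem~\ref{thm: realization}. It remains to show that if $\Tri$ is thick and $X$ is compact with $\supp X\subset\supp\Tri$, then $X\in\Tri$.

Put $W=\MUP\otimes X$, and let $\Sri\subset\Derived(B)^\compact$ be the thick subcategory generated by $\MUP\otimes\Tri$. By Lemma~\ref{lem: nilpotence} it suffices to show that $W\in\Sri$. Suppose not.

Consider the ideals of $\Lambda$ such that $W/x\notin\Sri$ for every finite sequence $x$ in the ideal. The zero ideal is one of them, so by Zorn's lemma there is a maximal one, $\pp$. It is proper, since $W/1=0$. By maximality and Lemma~\ref{lem: Koszul}(1):
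\begin{equation}
\label{eq: maximal}
\text{for each $a\notin\pp$ there is a finite sequence $y$ in $\pp$ with $W/(a,y)\in\Sri$.}
\end{equation}
The same holds for any longer sequence $y$. So Lemma~\ref{lem: Koszul}(2) shows that $\pp$ is prime.

We claim that $(W/x)_\pp\notin\loc(\Sri)$ for every finite sequence $x$ in $\pp$. Otherwise the map $W/x\to(W/x)_\pp$ factors through an object of $\Sri$. Clearing denominators, the action of some $a\notin\pp$ on $W/x$ factors through an object of $\Sri$. Choose $y$ as in~\eqref{eq: maximal}, containing $x$. In the quotient category $\Derived(B)^\compact/\Sri$, the element $a$ acts invertibly on $W/y$. It also acts nilpotently there, because $W/y\in\thick(W/x)$. So $W/y\in\Sri$, which contradicts the choice of $\pp$ and proves the claim.

In particular $W_\pp\neq0$, so $\pp\in\supp X$. By hypothesis there is $Y\in\Sri$ with $Y_\pp\neq0$. Proposition~\ref{pro: local} gives a finite sequence $x$ in $\pp$ with $B_\pp/x\in\thick(Y_\pp)$. Then
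\[(W/x)_\pp\in\thick(B_\pp/x)\subset\thick(Y_\pp)\subset\loc(\Sri),\]
contrary to the claim.\qed

\subsection*{Proof of Theorem~\ref{thm: Lie}}
The statement for $G$ follows from Theorem~\ref{thm: general} and Lemma~\ref{lem: loop group is ci}. Put $R=k[\Omega G]$.

For $M=G/H$ we view modules as local systems. The projection $\pi:G\to M$ gives the restriction functor $\pi^*$ and its left adjoint $\pi_!$, and $\supp X=\supp\pi^*X$ by definition. The functor $\pi_!$ preserves compact objects. So does $\pi^*$, because it sends the generator $k[\Omega M]$ to the compact module $X_H$ of the submanifold $H\subset G$.

We claim that
\begin{equation}
\label{eq: descent}
\thick(\pi_!\pi^*X)=\thick(X)\qquad\text{for every compact $X$.}
\end{equation}
By Lemma~\ref{lem: nilpotence} we may replace $k$ by $\MUP\otimes k$. Choose subgroups $1=H_0\subset H_1\subset\dots\subset H_e=H$ such that each $H_j/H_{j-1}$ is the unit sphere of a complex representation of $H_j$. Then $\pi$ is a composite of maps $\rho:G/H_{j-1}\to G/H_j$, each of which is the sphere bundle of a complex vector bundle of some rank $d>0$. For any local system $Y$ on $G/H_j$, the Thom isomorphism gives a cofibre sequence
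\[\rho_!\rho^*Y\to Y\to\Sigma^{2d}Y,\]
whose second map is the action of the Euler class. This class vanishes at a point of the finite connected complex $G/H_j$, so it is nilpotent. Hence $\thick(\rho_!\rho^*Y)=\thick(Y)$, and~\eqref{eq: descent} follows by induction on $e$.

Suppose now that $\supp X\subset\supp\Tri$. The case of $G$ gives $\pi^*X\in\thick(\pi^*\Tri)$. Applying $\pi_!$ and~\eqref{eq: descent}, we get $X\in\Tri$.

Every compact module has admissible support contained in $\supp k[\Omega M]=\supp X_H$. Conversely, let $I$ be finitely generated and invariant, with $\vv(I)\subset\supp X_H$. Choose a compact $R$-module $Y$ with support $\vv(I)$. Since $G\times_MG\cong G\times H$, base change identifies $\pi^*\pi_!Y$ with the convolution $Y\otimes_RX_H$. By Corollary~\ref{cor: tensor}, $\supp\pi_!Y=\vv(I)$.\qed

\subsection*{Proof of Corollary~\ref{cor: string}}
By Dwyer and Greenlees~\cite{DG}, the evaluation map in (1) is the colocalization of $X_{N'}$ with respect to the compact module $X_N$. So it is an equivalence exactly when $X_{N'}\in\thick(X_N)$, and Theorem~\ref{thm: Lie} applies.

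For (2), let $k_M$ denote the constant local system, and first take $k=\sphere$. With $\tilde N=\pi^{-1}N$ we have $\pi^*X_N=X_{\tilde N}$. The convolution of $X_{\tilde N}$ with $k_G$ is $k_G\otimes\Sigma^\infty_+\tilde N$, which has $k_G=\pi^*k_M$ as a retract. So $\supp k_M\subset\supp X_N$, and $k_M\in\thick(X_N)$. By base change, the last statement holds for every $k$.

Put $R=k[\Omega M]$. The map $\varphi_N$ is induced by the map from $R$ to its $X_N$-completion~\cite[Section 4]{Shamir}. So we must show that $\Hom_R(W,R)=0$ whenever $\Hom_R(X_N,W)=0$. For such $W$, the cohomology $\Hom_R(k_M,W)$ of $M$ with coefficients in $W$ vanishes. As $M$ is a finite complex, the same is true for $\pi_0k\otimes_kW$. By Poincar\'e duality, the homology of $M$ with coefficients in $\pi_0k\otimes_kW$ vanishes too. Hence there are no nonzero maps from $W$ to any suspension of a constant local system of $\pi_0k$-modules. Since $k$ is connective and $M$ is simply connected, the Postnikov layers of $R$ are of this form. So $\Hom_R(W,R)=0$.\qed

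\subsection*{Proof of Theorem~\ref{thm: periodicity}}
Call a self-map $f$ a \emph{$\theta$-map} if $\MU\otimes f$ is multiplication by a positive power of $\theta$. We use the following observation several times. If $a$ and $b$ commute in a ring in which $p$ and $a-b$ are nilpotent, then $a^{p^j}=b^{p^j}$ for large $j$. Note that $p$ acts nilpotently on every compact module supported in $\vv(I)$, by Lemma~\ref{lem: support is admissible} and the nilpotence theorem.

\emph{One example.}
Consider the $\EE_2$-ring $R[t]=R\otimes\sphere[\Omega SU(2)]$, where $t$ has degree $2$. Its bordism is the coherent ring $\Lambda[t]$, and $t$ is primitive. So the ideal $I'=I\Lambda[t]+(t^d-\theta)$ is invariant. By Theorem~\ref{thm: realization} there is a compact $R[t]$-module $Y$ with support $\vv(I')$.

By Lemma~\ref{lem: support is admissible}, $t^d-\theta$ acts nilpotently on $\MU\otimes Y$. So $\MU\otimes Y$ lies in the thick subcategory generated by $(\MU\otimes R[t])/(t^d-\theta)$, which is free of rank $d$ over $\MU\otimes R$. Thus $\MU\otimes Y$ is compact over $\MU\otimes R$. Since $\pi_0(\MU\otimes R)=\pi_0R$, the complex $\pi_0R\otimes_RY$ is perfect. As $Y$ is bounded below and $R$ is connective, the usual induction on cells shows that $Y$ is a compact $R$-module.

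The support of $Y$ over $R$ is the image of $\vv(I')$ in $\spec\Lambda$, which is $\vv(I)$. By the observation, a power of the self-map $t^d$ of $Y$ is a $\theta$-map.

\emph{The general case.}
By Theorem~\ref{thm: general}, every compact module supported in $\vv(I)$ lies in $\thick(Y)$. It remains to show that, among these modules, having a $\theta$-map is a thick property. We follow~\cite[Section 3]{HS}.

Let $f$ and $f'$ be $\theta$-maps of the same degree on $X$ and $X'$, and let $u:X\to X'$ be any map. By duality there is a compact module $Z$ with $\Hom_R(W,Z)\simeq\Hom_R(X\otimes_RW,X')$, naturally in $W$. The maps $f$ and $f'$ induce commuting self-maps $a$ and $b$ of $Z$. After tensoring with $\MU$, these represent precomposition and postcomposition with the same power of $\theta$. They then agree, because $\theta$ acts naturally. The nilpotence theorem for $\End_R(Z)$ shows that $a-b$ is nilpotent. So $a^{p^j}=b^{p^j}$ for large $j$, and therefore
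\[uf^{p^j}=(f')^{p^j}u.\]

Taking $u$ to be an idempotent shows that a retract of $X$ has a $\theta$-map. For general $u$, replace $f$ and $f'$ by powers which commute with $u$, and which become $\theta^N$ after tensoring with $\MU$. Extend them to a self-map $g$ of the cofibre of $u$. The difference $(\MU\otimes g)-\theta^N$ is part of an endomorphism of an exact triangle whose other two components are zero, so its square is zero. By the observation, a power of $g$ is a $\theta$-map.\qed

\subsection*{The examples}

\begin{example}
If $k$ is complex oriented, then $\MU_*k=\pi_*k[b_1,b_2,\dots]$. So $\MU$, $\mathrm{ku}$, $\mathrm{KU}$ and the regular Noetherian rings are $\MU$-regular. The ring $\MU_*\mathrm{tmf}$ is polynomial over $\Int$ by~\cite{MathewTmf}, and $\MU_*X(n)=\MU_*[b_1,\dots,b_{n-1}]$.

For an ordinary regular Noetherian ring $k$ and a $k[\Omega G]$-module $X$, we have $\MU_*X=\pi_*X[b_1,b_2,\dots]$. Theorem~\ref{thm: Lie} then says that a compact module $X$ finitely builds a compact module $Y$ exactly when the support of $\pi_*X$ over $H_*(\Omega G;k)$ contains that of $\pi_*Y$. Thus the criterion of~\cite{Shamir} holds for every connected compact Lie group, torsion primes included.
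\end{example}

\begin{example}
\label{ex: SU2}
Let $G=SU(2)$ and $k=\sphere$, so that $\Lambda=\MU_*[t]$. The constant Moore spectrum $X=\sphere/p$ has support $\vv(p,t)$. The proof of Theorem~\ref{thm: periodicity} gives a compact module $Y$ with support $\vv(p,t^{p-1}-v_1)$. The underlying spectra of $X$ and $Y$ are both finite of type $1$. Their integral homology groups are nonzero finite $p$-groups, so both are supported at the single prime $(p,t)$ of $H_*(\Omega G;\Int)$. Yet neither of $X$ and $Y$ finitely builds the other, since neither support in $\spec\Lambda$ contains the other.
\end{example}

\begin{example}
\label{ex: Wu}
The second part of Theorem~\ref{thm: Lie} fails for $M=SU(3)/SO(3)$ and $k=\sphere$. The tangent bundle of $M$ becomes trivial on $SU(3)$. So the local system of spheres $\sphere^{TM}$ has the same support as the constant system $\sphere_M$. We show that $\sphere^{TM}\notin\thick(\sphere_M)$.

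Let $K(1)=\mathrm{KU}/2$. The augmentation ideal of $K(1)_*(\Omega M)$ acts nilpotently on the $K(1)$-homology of every object of $\thick(\sphere_M)$. On the one-dimensional module $K(1)_*\sphere^{TM}$ it would therefore act as zero. This would mean that the monodromy $\Omega M\to\GL_1\sphere$ represents the class $1\in K(1)^0(\Omega M)$.

However, $\pi_2M=\Int/2$ and $w_2(M)\neq0$. So there is a map $\mathbb{R}P^2\to\Omega M$ on which the monodromy, minus $1$, is an extension of $\eta\in\pi_1\sphere$. The Toda bracket of the unit of $\mathrm{KU}$, $\eta$ and $2$ is the Bott class modulo $2$. Hence this extension represents the generator of $\widetilde{\mathrm{KU}}{}^0(\mathbb{R}P^2)=\Int/2$, which is nonzero in $K(1)$-cohomology.
\end{example}

\begin{thebibliography}{99}

\bibitem{Angeltveit} V.~Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. 12 (2008), 987--1032.

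\bibitem{BGS} D.~J. Benson, J.~P.~C. Greenlees and S.~Shamir, \emph{Complete intersections and mod $p$ cochains}, Algebr. Geom. Topol. 13 (2013), 61--114.

\bibitem{BIK} D.~J. Benson, S.~B. Iyengar and H.~Krause, \emph{Stratifying triangulated categories}, J. Topol. 4 (2011), 641--666.

\bibitem{BCT} A.~J. Blumberg, R.~L. Cohen and C.~Teleman, \emph{Open-closed field theories, string topology, and Hochschild homology}, Contemp. Math. 504 (2009), 53--76.

\bibitem{Bott} R.~Bott, \emph{The space of loops on a Lie group}, Michigan Math. J. 5 (1958), 35--61.

\bibitem{BHLM} R.~Burklund, M.~Hausmann, I.~Levy and L.~Meier, \emph{Periodicity in $G$-spectra}, arXiv:2612.04707.

\bibitem{DS} I.~Dell'Ambrogio and D.~Stanley, \emph{Affine weakly regular tensor triangulated categories}, Pacific J. Math. 285 (2016), 93--109.

\bibitem{SGA3} M.~Demazure and A.~Grothendieck (eds.), \emph{Sch\'emas en groupes I (SGA 3)}, Lecture Notes in Math. 151, Springer, 1970.

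\bibitem{DHS} E.~S. Devinatz, M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988), 207--241.

\bibitem{DG} W.~G. Dwyer and J.~P.~C. Greenlees, \emph{Complete modules and torsion modules}, Amer. J. Math. 124 (2002), 199--220.

\bibitem{EKMM} A.~D. Elmendorf, I.~Kriz, M.~A. Mandell and J.~P. May, \emph{Rings, modules, and algebras in stable homotopy theory}, Math. Surveys Monogr. 47, Amer. Math. Soc., 1997.

\bibitem{FH} W.~Fulton and J.~Harris, \emph{Representation theory}, Grad. Texts in Math. 129, Springer, 1991.

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, quatri\`eme partie}, Publ. Math. IH\'ES 32 (1967).

\bibitem{HW} J.~Hahn and D.~Wilson, \emph{Quotients of even rings}, arXiv:1809.04723.

\bibitem{HS} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998), 1--49.

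\bibitem{KL} N.~J. Kuhn and C.~J.~R. Lloyd, \emph{Chromatic fixed point theory and the Balmer spectrum for extraspecial 2-groups}, arXiv:2008.00330.

\bibitem{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{MathewThick} A.~Mathew, \emph{A thick subcategory theorem for modules over certain ring spectra}, Geom. Topol. 19 (2015), 2359--2392.

\bibitem{MathewTmf} A.~Mathew, \emph{The homology of tmf}, Homology Homotopy Appl. 18 (2016), no.~2, 1--29.

\bibitem{MathewRational} A.~Mathew, \emph{Residue fields for a class of rational $\mathbf{E}_\infty$-rings and applications}, arXiv:1406.4947.

\bibitem{Mitchell} S.~A. Mitchell, \emph{Finite complexes with $A(n)$-free cohomology}, Topology 24 (1985), 227--246.

\bibitem{Neeman} A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992), 547--566.

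\bibitem{Ravenel} D.~C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Stud. 128, Princeton Univ. Press, 1992.

\bibitem{Shamir} S.~Shamir, \emph{On the string topology category of compact Lie groups}, arXiv:1301.2688.

\end{thebibliography}

\end{document}
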